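\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Oo}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\DeclareMathOperator{\rk}{rk}
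\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Invariant curves of non-Liouvillian foliations]{Invariant curves of non-Liouvillian plane foliations have degree at most $d^{O(\log d)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be a holomorphic foliation of degree $d$ on $\PP^2$ with no Liouvillian first integral. We prove that its invariant algebraic curves have degree at most $d^{c\log d}$, where $c$ is an absolute constant. Nothing is assumed about the singularities or the genus. This is an effective solution of the Poincar\'e problem in the form conjectured by Lins Neto. The proof combines Bogomolov's inequality for bundles of transverse jets with a Wronskian built from a general bundle with few sections.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

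\section{Introduction}

Since Darboux, first integrals of planar polynomial vector fields have been built out of invariant algebraic curves. To find these curves one needs a bound for their degree, and Poincar\'e \cite{Poi91} asked for such a bound. We work with the induced foliation $\FF$ on $\PP^2$. Its \emph{degree} $d$ is the number of its tangencies with a general line.

No function of $d$ works for all foliations, as the pencils $y^p=cx^q$ show. Lins Neto \cite{LN02} proved that fixing the analytic types of the singularities does not help. By Moulin Ollagnier \cite{MO01}, neither does excluding rational first integrals. All these examples belong to the following class.

\begin{definition}\label{def:affine}
A foliation given by a rational $1$-form $\omega$ is \emph{transversely affine} if $d\omega=\omega\wedge\eta$ for some closed rational $1$-form $\eta$.
\end{definition}

By Singer's theorem \cite{Sin92} these are exactly the foliations with a Liouvillian first integral. One expects no other exceptions.

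\begin{conjecture}[Lins Neto; see \cite{GGG06}]\label{conj:LN}
There is a function $B(d)$ such that a foliation of degree $d$ with an irreducible invariant curve of degree greater than $B(d)$ has a Liouvillian first integral.
\end{conjecture}

Table~\ref{tab:state} lists the closest earlier results, with $n$ denoting the degree of an invariant curve $C$. Cerveau--Lins Neto \cite{CLN91} and Carnicer \cite{Car94} restrict the singularities of $C$ or of $\FF$. Pereira \cite{Per02} used the birational theory of foliations to obtain bounds involving the genus of $C$. For pencils this was developed by Pereira--Svaldi \cite{PS19}, Spicer--Svaldi \cite{SS23} and Vassiliadis \cite{Vas25}. Cousin--Lins Neto--Pereira \cite{CLP22} treated the Liouvillian foliations themselves. Recently Huang--Liu--Zhang \cite{HLZ26} showed that the existence of a rational first integral is decidable. Their argument needs a pencil, and gives no bound for isolated invariant curves.

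\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
hypothesis & conclusion & reference\\
\midrule
$C$ nodal & $n\le d+2$ & \cite{CLN91}\\
no dicritical point on $C$ & $n\le d+2$ & \cite{Car94}\\
$\FF$ of general type & bound in $d$, genus and plurigenera & \cite{Per02}\\
non-isotrivial pencil, genus $\ge2$ & bound in $d$ and genus & \cite{PS19,SS23,Vas25}\\
Liouvillian, not a pencil, $d\ge2$ & some $C$ has $n\le12(d-1)$ & \cite{CLP22}\\
pencil over $\overline{\mathbb Q}$ & $n$ is computable & \cite{HLZ26}\\
\textbf{not Liouvillian} & $n\le d^{c\log d}$ & \textbf{Theorem~\ref{thm:main}}\\
\bottomrule
\end{tabular}
\caption{Degree bounds in the Poincar\'e problem.}\label{tab:state}
\end{table}

We show that $B(d)$ can be taken to be quasi-polynomial.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\FF$ be a foliation of degree $d\ge2$ on $\PP^2$ which is not transversely affine. Then every irreducible $\FF$-invariant curve $C$ satisfies
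\[
\deg C\le d^{\,c\log d}.
\]
\end{theorem}

We have not computed $c$. The bound becomes polynomial if one takes into account the length of the resolution of $C$.

\begin{theorem}\label{thm:s}
In the same situation, let $s$ be the least number of point blow-ups which make $C$ smooth. Then $\deg C\le c\,d\,(s+d^2)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $v$ be a planar polynomial vector field of degree $m\ge2$ without a Liouvillian first integral. Then the union of its invariant algebraic curves has degree $m^{O(\log m)}$. If $v$ is real, it has at most $m^{O(\log m)}$ algebraic limit cycles.
\end{corollary}

Earlier explicit bounds for algebraic limit cycles \cite{LRS10,Zha11} restrict the singularities on the invariant curves. The preprint \cite{OAI26} gives uniform finiteness for all limit cycles.

\medskip
The proof has three steps.

\smallskip
\emph{(1) A bundle with few sections (\S\ref{sec:E}).} On the resolution of $C$ we construct a bundle $E$ whose slope on $C$ exceeds $g(C)-1$ by only $\rho=O(s+d^2)$. Its twists have almost exactly the expected number of sections, and these are separated by jets of order $O(\rho)$ along a leaf. General bundles are used here in the manner of \cite{ACK07}, and the estimates follow the pattern of tilt stability \cite{Bri08}.

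\smallskip
\emph{(2) The Wronskian (\S\ref{ss:wronskian}).} We take sections of $E(4C)$ which depend polynomially on the $2$-jet of a first integral. Their Wronskian along $\FF$ reduces to a rational function with few poles, which vanishes on $C$ to high order. This gives Theorem~\ref{thm:s}. The Wronskian is a variant of the extactic curves of \cite{Per01}. We estimate its order through an adapted basis, as is usual in Diophantine arguments such as \cite{CZ08}.

\smallskip
\emph{(3) Long chains of blow-ups (\S\ref{ss:chains}).} The number $s$ is not bounded a priori, because a node $x\partial_x+\lambda y\partial_y$ with $\lambda\in\mathbb N$ can require $\lambda$ blow-ups. Applying Bogomolov's inequality to a bundle of jets, as in Reider's method \cite{Rei88}, we show that long chains of small multiplicity force heavier chains of larger multiplicity. This can be repeated only $O(\log d)$ times.

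\section{Plane foliations and their invariant curves}

In this section we fix notation, resolve the invariant curve, and state the general theorems that we use.

\subsection{Definitions and basic invariants}

Our reference is \cite{Bru15}. A foliation on a smooth projective surface $Y$ is locally generated by a vector field $v=A\partial_x+B\partial_y$ with isolated zeros. It has a normal bundle $N$ and a canonical bundle $K_\FF=K_Y+N$, and
\begin{equation}\label{eq:count}
\operatorname{length}\Sing(\FF)=c_2(Y)+K_Y\cdot N+N^2 .
\end{equation}
On $\PP^2$ we have $N=\Oo(d+2)$ and $K_\FF=\Oo(d-1)$. Blowing up a singular point subtracts $l\ge1$ times the exceptional curve from $N$.

Let $C$ be a smooth invariant curve of genus $g$, and $Z$ the divisor of zeros of $v|_C$. Then $N^*(C)\subset\Omega^1_Y(\log C)$, and the residue gives $N|_C\cong\Oo_C(C)\otimes\Oo_C(Z)$. Thus
\begin{equation}\label{eq:index}
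N\cdot C=C^2+\deg Z,\qquad K_\FF\cdot C=2g-2+\deg Z .
\end{equation}

\begin{notation}
From now on $\FF$ and $C$ are as in Theorem~\ref{thm:main}. We may and do assume $n:=\deg C\ge4(d+2)$. The letter $c$ and all implied constants are absolute. We fix general affine coordinates on $\PP^2$ and put
\[
\KK=\CC(x,y),\qquad R=B/A,\qquad \delta=\partial_x+R\,\partial_y .
\]
\end{notation}

\subsection{Variational equations}

For a local first integral $w$, the functions $a=w_y$ and $b=w_{yy}/w_y$ satisfy
\begin{equation}\label{eq:var}
\delta a=-R_y\,a,\qquad \delta b=-R_y\,b-R_{yy}.
\end{equation}
We use these formulas to extend $\delta$ to the polynomial ring $\KK[a,b]$.

\begin{lemma}\label{lem:constants}
The second equation in \eqref{eq:var} has no solution in $\KK$, and the first has no non-zero solution algebraic over $\KK$. The field of constants of $(\KK(a,b),\delta)$ is $\CC$.
\end{lemma}

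\begin{proof}
A rational solution $b$ gives the closed form $\eta=b\,dy-(R_y+Rb)\,dx$, with $d\omega=\omega\wedge\eta$ for $\omega=dy-R\,dx$. This is excluded. An algebraic solution $a\ne0$ gives the algebraic solution $b=a_y/a$, whose normalized trace is rational. A non-constant first integral $w\in\KK$ gives the solution $a=w_y$, so the constants of $\KK$ are $\CC$.

Let $\Phi$ be the numerator or the denominator of a non-zero constant of $\KK(a,b)$, written in lowest terms. Since $\delta$ does not raise degrees, $\delta\Phi\in\KK\Phi$. Write $\Phi=\sum a^i\Phi_i(b)$. If some $\Phi_i$ had positive degree, the mean of its roots would be a rational solution of the second equation. If $\Phi_i$ and $\Phi_k$ were non-zero with $i\neq k$, then $(\Phi_k/\Phi_i)^{1/(i-k)}$ would solve the first. So the constant has the form $ha^i$ with $h\in\KK$. As before $i=0$, and then $h\in\CC$.
\end{proof}

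\subsection{Resolution of the curve}

A singular point of $\FF$ is \emph{elementary} if the linear part of $v$ is not nilpotent. Blowing it up produces only elementary points. An elementary point either has at most two separatrices, smooth and transverse, or is a \emph{linear node}: in suitable coordinates $v=\alpha x\partial_x+\beta y\partial_y$ with coprime integers $1\le\alpha\le\beta$.

\begin{theorem}[{\cite[\S8]{IY08}}]\label{thm:IY}
A singular point of Milnor number $\mu$ is resolved into elementary points by at most $2\mu+1$ blow-ups.
\end{theorem}

For an integer $M\ge1$, let $X_M$ be obtained from $\PP^2$ by successively blowing up those singular points of the strict transform of $C$ at which $\FF$ is not elementary or the curve has multiplicity greater than $M$. Let $s_M$ be the number of blow-ups and $N_M$ the normal bundle of the foliation on $X_M$. Put $X=X_1$, $s=s_1$ and $N=N_1$.

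All strict transforms of $C$ are again called $C$. On $X$ this curve is smooth, and $C^2$, $g$, $Z$ always refer to $X$. We pull back line bundles to $X$ without changing notation, and $H$ is the class of a line. If $m_i\ge2$ is the multiplicity of $C$ at the $i$-th centre, we set
\[
\Omega(M):=(N_M-N)\cdot C=\sum l_im_i\qquad(\text{sum over the centres of }X\to X_M).
\]

\begin{definition}\label{def:resonant}
At a linear node $p\in X_M$ the curve $C$ has an equation
\[
f=x^{\epsilon}y^{\epsilon'}\prod_{i=1}^{r}(y^\alpha-c_ix^\beta),\qquad \epsilon,\epsilon'\in\{0,1\},\quad c_i\ne0 .
\]
Put $m_p=\deg_yf=r\alpha+\epsilon'$ and $\lambda_p=\beta/\alpha$. We call $p$ \emph{resonant} if $m_p\ge2$. In that case $\alpha\le m_p\le M$.
\end{definition}

\begin{lemma}\label{lem:resolution}
\begin{enumerate}
\item The numbers $N_M^2$, $K_{X_M}\cdot N_M$ and the length of the singular scheme on $X_M$ are $O(s_M+d^2)$. Moreover $\deg Z=O(d^2)$.
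\item The curve $C$ has $O(d^2)$ singular points on $X_M$, and those which are not resonant are ordinary double points. Summing over the resonant points,
\[
s=s_M+\sum_p\lambda_p+O(d^2M),\qquad \Omega(M)=\sum_pm_p\lambda_p+O(d^2M).
\]
For $M_0\le M$ we have $\Omega(M_0)\le\sum_{m_p\le M_0}m_p\lambda_p+O(d^2M)$.
\item $C^2\ge-s-O(d^2)$, $\ \Omega(M)=O(dn)$ and $s_M=O(dn/M+d^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:count}, after any sequence of blow-ups the singular scheme has length
\[
d^2+d+1-\sum(l_i^2-l_i-1).
\]
Perform the blow-ups at non-elementary points first. There are $O(d^2)$ of them by Theorem~\ref{thm:IY}. Since the length is non-negative, they have $\sum l_i^2=O(d^2)$, and the length afterwards is $O(d^2)$.

Consider a remaining singular point of $C$. If it is not a linear node, it is an ordinary double point. One blow-up with $l=1$ resolves it and preserves the orders of $v$ on the two branches. The order of $v$ on a smooth branch is at most the Milnor number.

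Blowing up a linear node $(\alpha,\beta)$ with $\alpha<\beta$ has $l=1$. It produces a node with exponents $\alpha,\beta-\alpha$, and a saddle which lies on at most one branch of $C$, a smooth one. For $\alpha=\beta$ we have $l=2$, and no singular point remains. So the centres above a linear node form a chain, with $l=1$ except perhaps at the last one, and the node contributes at most $3$ to $\deg Z$. Hence $\sum(l_i^2-1)=O(d^2)$ over all centres. This proves (i) and the first sentence of (ii).

Above a resonant point the first $\lfloor\lambda_p\rfloor$ centres have multiplicity $m_p$, except that the first may have multiplicity $m_p+1$. After them both exponents are at most $\alpha$, so the remaining multiplicities add up to $O(m_p)$. The rest of (ii) follows.

For (iii), the line bundle $N^*(C)\subset\Omega^1_X(\log C)$ is not big, by the Bogomolov--Sommese theorem \cite[Cor.~6.9]{EV92}. Its degree $n-d-2$ is positive, so
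\[
0\ge(C-N)^2=N^2-C^2-2\deg Z .
\]
Since $N^2=-s+O(d^2)$, this bounds $C^2$. Summing over all centres, \eqref{eq:index} now gives $\sum l_im_i\le(d+2)n+s+O(d^2)$. As $\sum l_im_i\ge2s$, we get $\sum l_im_i=O(dn)$, which implies the last two estimates.
\end{proof}

\subsection{Two general theorems}

For a torsion-free sheaf $U$ of rank $r$ on $X$ put $\mu(U)=c_1(U)\cdot H/r$ and $\Delta(U)=c_1^2-2r\operatorname{ch}_2$. Semistability and Harder--Narasimhan (HN) filtrations refer to the nef and big class $H$.

\begin{theorem}[Bogomolov; {\cite[\S3]{Lan04}}]\label{thm:bog}
If $U$ is semistable, then $\Delta(U)\ge0$. Consequently, by the Hodge index theorem, every torsion-free $U$ satisfies $\Delta(U)\ge-r^2(\mu_{\max}-\mu_{\min})^2$.
\end{theorem}

\begin{theorem}[Non-commutative rank; \cite{FR04,IQS17}, see also \cite{DM18}]\label{thm:nc}
Let $\mathcal B$ be a linear space of maps $V_1\to V_2$ between finite-dimensional complex vector spaces. For all sufficiently divisible $k$, a general element of $\mathcal B\otimes\operatorname{End}(\CC^k)$ has kernel of dimension
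\[
k\cdot\max_{V\subset V_1}(\dim V-\dim\mathcal BV).
\]
\end{theorem}

\section{Bundles of transverse jets}

We need two kinds of jet bundles. The first controls $C^2$ and the resonant points. The second enters the Wronskian.

\subsection{Jets of the equation of $C$}

Give the variable $u_i$ weight $i$, and put $S(Y)=Y+\sum_{i\ge1}u_iY^{i+1}$. For $h\ge1$ define derivations of $\CC[u_1,u_2,\dots]$ by
\[
\sg_hS=Y^hS,\qquad \se_hS=Y^{h+1}S'.
\]
They lower the weight by $h$ and do not raise the degree. They span a Lie algebra $\mathfrak n$, in which $[\se_1,\sg_h]=\pm h\,\sg_{h+1}$. If $u_h$ is the last variable occurring in $w$, then $\sg_hw=\partial w/\partial u_h\ne0$. Therefore
\begin{equation}\label{eq:primitive}
\se_1w=\sg_1w=0\ \Longrightarrow\ w\in\CC .
\end{equation}

\begin{definition}
A \emph{jet module} is a finite-dimensional subspace $W\subset\CC[u_1,u_2,\dots]$ which is graded by weight, contains $1$ and is stable under $\mathfrak n$. We write $P=\dim W$, let $j\ge1$ be an upper bound for its weights, and let $\bar\jmath=P^{-1}\sum i\dim W_i$ be the mean weight.
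\end{definition}

Fix $M$. Let $p$ be a regular point of $\FF$ on $X_M$, and $f$ a local equation of $C$, which is a unit if $p\notin C$. Consider the germs $F$ at $p$ with
\[
v(F)=\frac{v(f)}{f}\,F,\qquad F(p)=0,\qquad dF(p)\ne0 .
\]
When $f$ is multiplied by a unit, so is $F$. In coordinates with $A(p)\neq0$, the restriction of $F$ to the vertical line is arbitrary, and we put $u_i(F)=\partial_y^{i+1}F/((i+1)!\,\partial_yF)$ at $p$.

A change of coordinates or of $f$ reparametrizes $S$, multiplies it by a unit and normalizes its first coefficient. Jet modules are stable under these substitutions. So $W$ defines a vector bundle on the regular locus, to which the flow of $v$ lifts. It is filtered by weight, with factors $N_M^i\otimes W_i$. Let $\WW$ be its reflexive, hence locally free, extension to $X_M$.

\begin{lemma}\label{lem:W}
Near a singular point, in any coordinates, sections of $\WW$ are polynomials in the $u_i$ with coefficients in $A^{-2j}\Oo$. Moreover $c_1(\WW)=P\bar\jmath\,N_M$ and $\Delta(\WW)\le cP^2j^2(s_M+d^2)$.
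\end{lemma}

\begin{proof}
The punctured neighbourhood is covered by $\{A\ne0\}$, with the variables $u_i$, and $\{B\ne0\}$, with the variables $u_i'$ defined by $\partial_x$. Differentiating the equation for $F$ shows that $A^{2i}Bu_i'$ is an affine function of $u_1,\dots,u_i$ with holomorphic coefficients. The first claim follows by Hartogs' theorem.

By symmetry $Au_i$ is regular on $\{B\ne0\}$. So for $w\in W_i$ the function $A^iw(u)$ is a section of $\WW$. Its image in $N_M^i\otimes W_i$ is $A^{2i}w$, because $\partial_y$ maps to $A$ times a generator of $N_M$. The same holds with $B$. Thus the factor of weight $i$ has colength at most $4i^2\dim W_i$ times the length of the singular scheme. Now apply Lemma~\ref{lem:resolution}(i).
\end{proof}

Along $C$ we may take $F=f$. At a resonant point the equation of Definition~\ref{def:resonant} is quasi-homogeneous. Hence on each branch other than $\{x=0\}$ we have $u_i(f)=\gamma_ix^{-i\lambda_p}$ with constants $\gamma_i$. We call the sequences $(\gamma_i)$, one for each such branch, the \emph{symbols} of $p$. There are at most $m_p$ of them, and $\gamma_i=0$ for $i\ge m_p$.

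\begin{proposition}\label{prop:ineq}
Let $W$ be a jet module with $P\ge2$ and $n\ge P^2j(d+2)$. For a resonant point $p\in X_M$, let $\pi_p$ be the largest weight of a homogeneous element of $W$ which is non-zero at some symbol of $p$. Then
\[
\Big(\bar\jmath+\frac{P-1}{2P}\Big)C^2+\sum_p(\bar\jmath-\pi_p)\,m_p\lambda_p\ \le\ c\big(Pj^2(s_M+d^2)+P^3d^2+jd^2M\big).
\]
\end{proposition}

\begin{proof}
Pull $\WW$ back to $X$. Evaluation at $F=f$ gives a surjection $\WW\to\Oo_C(\Pi)$ for some divisor $\Pi$ on $C$. Its kernel $V$ is stable under $v$ away from the exceptional curves, and
\begin{equation}\label{eq:DeltaV}
\Delta(V)=\Delta(\WW)-2P\bar\jmath\,N_M\cdot C-(P-1)C^2+2P\deg\Pi .
\end{equation}

We bound $\deg\Pi$ by Lemma~\ref{lem:W}. At a resonant point, a branch $y^\alpha=c_ix^\beta$ contributes at most $\pi_p\beta+2j\alpha$. The branch $\{y=0\}$ contributes at most $\pi_p\lambda_p+2j$, and the branch $\{x=0\}$, treated with the $u_i'$, at most $3j$. At all other points we can take $f=y$ or $f=xy$. Then $u_i(f)=0$, and a branch contributes at most $2j$ times the order of $v$ on it. By Lemma~\ref{lem:resolution} and \eqref{eq:index},
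\[
\deg\Pi\le\sum_p\pi_pm_p\lambda_p+O(jd^2M),\qquad N_M\cdot C=C^2+\sum_pm_p\lambda_p+O(d^2M).
\]
In view of \eqref{eq:DeltaV}, it suffices to prove $\Delta(V)\ge-P^4d^2$.

Suppose this fails. By Theorem~\ref{thm:bog}, two consecutive HN slopes of $V$ differ by more than $d$. Let $V'\subset V$ be the term of the filtration at this gap. On $\PP^2$ minus a finite set, differentiation along $\FF$ induces an $\Oo$-linear map $V'\to(V/V')(d-1)$. It is zero by comparison of slopes, so $V'$ is $\delta$-stable. Since $\mu(V')>\mu(V)\ge-n/P$ and $\rk V'<P$, we have
\begin{equation}\label{eq:degV}
\deg V'>-n+n/P .
\end{equation}

Let $i$ be the lowest weight in which $V'$ has a non-zero graded piece. Over $\KK$ this piece is a $\delta$-stable subspace of $\KK\otimes W_i$. By Lemma~\ref{lem:constants} it is spanned by elements of $W_i$. Take such an element $w\ne0$, and its unique lift $\Phi=w+\Phi_{i-1}+\cdots$ to $V'\otimes\KK$.

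We claim that $\Phi$ is not a section of $V$ at the generic point of $C$. This is clear if $i=0$, so let $i\geq1$. Let $f$ be the affine equation of $C$, and put $\kappa=\delta f/f$ and $\varphi=f_y/f$. Then $\delta\varphi+R_y\varphi=\kappa_y$, and the equation for $F$ gives
\[
\delta S=\big(\kappa(y+Y)-\kappa(y)+R_y\big)S-\big(R(y+Y)-R(y)\big)S' .
\]
Hence $\delta w=-iR_yw+\kappa_y\sg_1w-\tfrac12R_{yy}\se_1w$ modulo weights below $i-1$. By minimality of $i$ we have $\delta\Phi=-iR_y\Phi$. Put $\Psi=\Phi_{i-1}+\varphi\,\sg_1w$. The terms of weight $i-1$ give, with $\delta$ acting on coefficients only,
\[
\delta\Psi+R_y\Psi=\tfrac12R_{yy}\,\se_1w .
\]
Lemma~\ref{lem:constants} forces first $\se_1w=0$ and then $\Psi=0$. By \eqref{eq:primitive} we have $\sg_1w\ne0$. So $\Phi_{i-1}=-\varphi\,\sg_1w$ has a pole along $C$, which proves the claim.

Each graded piece of $V'$ lies in some $N_M^k\otimes W_k$ with $k\le j$, and by the claim the lowest one is not saturated along $C$. Thus $\deg V'\le Pj(d+2)-n$. With \eqref{eq:degV} this gives $n<P^2j(d+2)$, a contradiction.
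\end{proof}

\begin{corollary}\label{cor:sigma}
Put $\sigma=s+d^2$. Then $C^2$, $N\cdot C$, $N^2$, $K_X\cdot N$ and $K_X^2$ are all $O(\sigma)$.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:ineq} with $W=\langle1,u_1\rangle$ and $M=1$ bounds $C^2$ from above. The rest is Lemma~\ref{lem:resolution} and \eqref{eq:index}.
\end{proof}

\subsection{Jets of first integrals}\label{ss:A}

At a regular point of $\FF$ on $X$, a change of coordinates replaces $(a,b)$ by $(\lambda a,\lambda b+\lambda')$, where $\lambda$ is a transition function of $N$. So the polynomials of degree at most $300$ in $a,b$ form a vector bundle on the regular locus. Let $\Aa$ be its reflexive extension to $X$. The substitutions
\begin{equation}\label{eq:borel}
(a,b)\longmapsto(t_1a,\ b+t_2a),\qquad t_1\in\CC^*,\ t_2\in\CC,
\end{equation}
do not depend on the coordinates. They act on $\Aa$ and commute with $\delta$.

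Put $\nu_i=\max(301-i,0)$. We have $\Aa=\bigoplus\Aa^{(i)}$, where $\Aa^{(i)}$ has degree $i$ in $a$ and rank $\nu_i$. The function $\zeta=b+2a$ transforms like $b$. Hence the polynomials in $\zeta,b$ of degree at most $l$ in $b$ form a reflexive subsheaf $\Aa_l\subset\Aa$, of rank $\sum_{i\le l}\nu_i$.

Next we define a valuation. Take coordinates with $\partial_y$ generically transverse to $C$, and a local equation $f$. Put
\[
\psi=\frac{f_{yy}}{f_y}-2\frac{f_y}f,\qquad \xi=a-\frac{f_y}{f},\qquad \eta=\frac{b-\psi}{f},\qquad
\val\Big(\sum h_{ik}\xi^i\eta^k\Big)=\min_{i,k}\ord_Ch_{ik}.
\]
Near a general point of $C$ we can write $f$ as a unit times a holomorphic first integral $z$. Then
\[
\frac{f_y}f=\frac{z_y}z+O(1),\qquad \psi=\frac{z_{yy}}{z_y}-2\frac{z_y}z+O(z).
\]
The main terms are the value of $a$ for $w=\log z$ and the value of $b$ for $w=1/z$, so they are exact solutions of \eqref{eq:var}.

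This has two consequences. First, a change of coordinates or of $f$ acts on each of $\xi,\eta$ by an invertible affine substitution which is regular at the generic point of $C$. So $\val$ is intrinsic. Second, $\val(\delta\Phi)\ge\val(\Phi)$ for all $\Phi$. Note also that $\val(a)=\val(b)=-1$ and $\val(\zeta)\ge0$.

\begin{lemma}\label{lem:A}
\begin{enumerate}
\item Each of $\Aa$, $\Aa^{(i)}$, $\Aa_l$ has a filtration with factors $I\otimes N^j$, where $0\le j\le300$ and $I$ is an ideal of colength $O(\sigma)$.
\item Let $0\le k\le303$. The quotient of $\Aa_{k+8}(4C)$ by the subsheaf $\{\val\ge-k\}$ has a filtration with at most $30(\nu_k+3)$ non-zero factors. Each is a subsheaf of some $N^j|_C(600Z)$ with $0\le j\le1000$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $dw=\hat a\,(A\,dy-B\,dx)$. The functions $\hat a=a/A$, $\ \hat b=\partial_y\log\hat a=b-A_y/A$ and $\check b=\partial_x\log\hat a$ are local sections of $\Aa$, also at singular points. They satisfy $A\check b+B\hat b=-A_x-B_y$. The leading terms of $\hat b$ and $\check b$ are $A$ and $-B$ times a generator of $N$. The corresponding sections for $\zeta$ are $\hat b+2A\hat a$ and $\check b-2B\hat a$.

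Filter by the leading monomial. Then every ideal $I$ contains $A^{300}$ and $B^{300}$, which gives (i). The same formulas show that sections of $\Aa$, as polynomials in $a,b$, have coefficients in $A^{-600}\Oo$.

(ii) Filter the quotient by $\val$, and then by the lexicographically leading monomial in $\xi,\eta$. In this filtration $\xi$ and $\eta$ behave as frames of $N$ and $N(C)$. So the term $f^m\xi^i\eta^{i'}$ defines a rational section of $N^{i+i'}((i'-m)C)|_C$, where $-304\le m<0$. Taking $f=y$ locally, we see that its poles are bounded by $600Z$. Since $\Oo_C(C)\cong N|_C(-Z)$, the factors have the stated form.

Their number is the length of the quotient at the generic point of $C$. There $f\psi$ is a unit, so $\Aa_{k+8}(4C)$ has the basis
\[
f^{-4}\,\zeta^m\,\big(f(b-\psi)\big)^i\,b^{\,l_m-i},\qquad 0\le m\le300,\quad 0\le i\le l_m:=\min(k+8,300-m).
\]
As $f(b-\psi)=f^2\eta$, this element has valuation at least $3i-l_m-4$. The length is therefore at most
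\[
\sum_{m,i}\max(l_m+4-k-3i,\,0).
\]
Each $m$ contributes at most $12+9+6+3=30$. It contributes nothing unless $m<304-k$, which leaves at most $\nu_k+3$ values.
\end{proof}

\section{A bundle with few sections}\label{sec:E}

In this section we construct the bundle $E$ and count the sections of its twists.

\subsection{Definitions}

Put $\rho=K\sigma$, where the integer $K$ is a large absolute constant to be fixed in \S\ref{ss:wronskian}. Until then implied constants do not depend on $K$. We assume $n\ge\rho$, since otherwise Theorem~\ref{thm:s} holds. Let
\[
\theta=(g-1+\rho)/n .
\]
As $2g-2\le K_\FF\cdot C\le(d-1)n$, we have $0<\theta\le d$. Put $c_0=5\rk\Aa$, and choose an integer $e\ge d+2$ such that
\[
s+1+c_0^2\,|C^2|\ \le\ \Lambda:=\tfrac12(e-\theta)(e+1-\theta)\ =\ O(\sigma).
\]
We shall take for $E$ the kernel of a general map
\begin{equation}\label{eq:E}
\Oo(eH)^{n_1}\longrightarrow\Oo((e+1)H)^{n_2},\qquad \frac{n_2}{n_1-n_2}=e-\theta,
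\end{equation}
with $n_1-n_2$ large. The map is surjective and $\mu(E)=\theta$. The restriction of $E$ to a general line is balanced: this is an open condition, and it holds for a suitable direct sum of the maps $\Oo^{i+1}\to\Oo(1)^i$ on $\PP^1$, twisted by $\Oo(e)$. By Serre duality,
\begin{equation}\label{eq:h2}
H^2(E\otimes L)=0\quad\text{for every line bundle $L$ with }L\cdot H>0 .
\end{equation}

For a coherent sheaf $U$, the function $\chi(U(tH))$ is a quadratic polynomial in $t$. It follows that
\[
\chi_E(U):=\frac{\chi(E\otimes U)}{\rk E}=\chi(U(\theta H))-\Lambda\rk U ,
\]
which depends only on $\theta$ and $e$. For $U$ torsion-free of rank $r>0$ put
\[
\Xi=\frac{c_1(U)}r+\theta H-\frac{K_X}2,\qquad h(U)=\Xi\cdot H,\qquad \tau(U)=\Xi\cdot C=\frac{c_1(U)\cdot C}{r}+\rho+\frac{C^2}2 .
\]
If $U$ is semistable, Riemann--Roch and Theorem~\ref{thm:bog} give $\chi_E(U)\le r\big(\tfrac12\Xi^2+\tfrac{s-1}8-\Lambda\big)$. The Hodge index theorem gives $\Xi^2\le h^2$ and $(\Xi-\frac hnC)^2\le0$. Hence for semistable $U$ with $|h|\le c_0n$,
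\begin{equation}\label{eq:basic}
\chi_E(U)<\tfrac12rh^2\qquad\text{and}\qquad\chi_E(U)\le rh\tau/n .
\end{equation}

Call $\Oo(iC+jN)$ \emph{standard} if $1\le i\le4$ and $|j|\le1000$. For large $K$ such a bundle has positive degree and $h\le5n$. By Corollary~\ref{cor:sigma},
\begin{equation}\label{eq:chiL}
\chi_E(\Oo(iC+jN))=i\rho+O(\sigma).
\end{equation}

\begin{definition}
Let $\GG$ be a subsheaf of $\Aa(4C)$ or of a standard line bundle. A \emph{test map} is a morphism $U\to\GG$, with $U$ torsion-free and possibly zero, such that the HN factors of $U$ have $h>0$ and those of the kernel have $h\le0$. Let $\varepsilon(\GG)$ be the maximum of $\chi_E(U)$ over all test maps.
\end{definition}

The first HN factor of $U$ maps non-trivially to $\GG$, so it has $h\le5n$. The quantity $rh$ is additive, and is at most $c_0n$ on the image. Thus every HN factor of $U$ or of the kernel has $|h|\le c_0n$, and \eqref{eq:basic} applies to it. It also follows that $\chi_E(U)$ is bounded above. Its denominators are bounded, so the maximum exists.

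\subsection{Sections and test maps}

\begin{lemma}\label{lem:general}
Given finitely many sheaves $\GG$ as above, one can choose $E$ so that $h^0(E\otimes\GG)\le\varepsilon(\GG)\rk E$ for all of them.
\end{lemma}

\begin{proof}
For a subspace $G\subset H^0(\GG(eH))$, let $G^+$ be the span of its products with linear forms. By Theorem~\ref{thm:nc}, for $(n_1,n_2)$ sufficiently divisible and $E$ general,
\[
h^0(E\otimes\GG)=\max_G\,(n_1\dim G-n_2\dim G^+).
\]
Fix $G$. Let $Q'$ be the kernel of $G\otimes\Oo\to\GG(eH)$, and $Q\subset Q'$ the part of its HN filtration with slopes $\ge-1$. Write $k=\rk Q$ and $u=-\deg Q$. We have $H^0(Q)=0$, and $H^2(Q)=0$ because $K_X\cdot H=-3$. So $\chi(Q)\le0$.

All sections of $Q'(H)$ lie in $Q(H)$. Let $Q_0(H)$ be the saturation of the subsheaf that they generate. Restricting to a general line, on which $Q_0(H)$ has no $H^1$, we get
\[
3\dim G-\dim G^+=h^0(Q_0(H))\le2\rk Q_0+\deg Q_0\le2k-u .
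\]
The last inequality holds because $\deg(Q/Q_0)\ge-\rk(Q/Q_0)$. Define the torsion-free sheaf $U$ by $U(eH)=(G\otimes\Oo)/Q$. Then
\[
\chi(E\otimes U)=(n_1-n_2)\big(\dim G-\chi(Q)\big)-n_2\big(2\dim G-2k+u\big)\ \ge\ n_1\dim G-n_2\dim G^+ .
\]

The kernel of $U\to\GG$ has slopes below $-e-1$, so its factors have $h<0$. The slopes of $U$ are at least $-e$. Consider an HN factor of $U$, of rank $r$, with $h\le0$; it has $|h|\le e-\theta$. Its direct image on $\PP^2$ is semistable of the same slope, and passing to the direct image does not decrease the Hilbert polynomial. So Bogomolov's inequality on $\PP^2$ gives $\chi_E\le r(\frac12h^2-\Lambda)<0$ for this factor. Removing all such factors yields a test map and does not decrease $\chi_E$.
\end{proof}

\begin{lemma}\label{lem:abel}
Let $U\to\GG$ be a test map with $\chi_E(U)=\varepsilon(\GG)>0$, with kernel $U'$ and image $U''$. Let $h_1$ be the value of $h$ on the first HN factor of $U$. Then $\chi_E(U')\ge0$ and
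\[
\tau(U'')\rk U''\ \ge\ \frac n{h_1}\,\chi_E(U)+\frac1{c_0}\,\chi_E(U').
\]
\end{lemma}

\begin{proof}
Let $r_i,h_i,\tau_i,\chi_i$ be the values of $\rk,h,\tau,\chi_E$ on the HN factors of $U$. Each term of the filtration gives a test map. So by maximality all the sums $\sum_{i\ge k}\chi_i$ are non-negative. The numbers $n/h_i$ increase with $i$. By \eqref{eq:basic} and summation by parts,
\[
\sum r_i\tau_i\ \ge\ \sum\frac n{h_i}\chi_i\ \ge\ \frac n{h_1}\chi_E(U).
\]
Use primes for the HN factors of $U'$. The quotient of $U$ by a term of this filtration also gives a test map. So all the sums $\sum_{i\le k}\chi'_i$ are non-negative. In particular $h_1'<0$, by \eqref{eq:basic}. The numbers $n/|h_i'|$ decrease and are at least $1/c_0$, whence
\[
-\sum r'_i\tau'_i\ \ge\ \sum\frac n{|h'_i|}\chi'_i\ \ge\ \frac1{c_0}\chi_E(U').
\]
Add the two inequalities.
\end{proof}

\subsection{Counting sections}

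Through \eqref{eq:E} and the affine coordinates, a section of $E\otimes\Aa(4C)$ has $n_1$ \emph{components} in $\KK[a,b]$.

\begin{proposition}\label{prop:E}
There are an integer $t=O(\rho)$ and a bundle $E$ as in \eqref{eq:E} with the following properties.
\begin{enumerate}
\item If $\Aa'$ is one of $\Aa$, $\Aa^{(i)}$, $\Aa_l$, then $h^0(E\otimes\Aa'(4C))=(4\rho\rk\Aa'+O(\sigma))\rk E$.
\item For $0\le j\le1000$ we have $h^0(C,E\otimes N^j(600Z))\le(\rho+O(\sigma))\rk E$.
\item There is a point $o\in\CC^4$ with the following property. A section of $E\otimes\Aa(4C)$ is zero if all its components $\Phi$ satisfy $(\delta^i\Phi)(o)=0$ for $0\le i<t$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the irreducibility of $C$ through two remarks about a divisor $\Gamma$ with $\Gamma\cdot H=O(n)$. If $\Gamma$ is effective, it contains $C$ with bounded multiplicity, so $\Gamma\cdot C\ge-O(\sigma)$. If $\Gamma\cdot C=O(\rho)$, then subtracting $C$ a bounded number of times shows that $h^0(\Oo(\Gamma))=O(\rho)$.

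\smallskip
\emph{Standard line bundles.} Let $L=\Oo(iC+jN)$ be standard, and suppose $\varepsilon(L)>0$. In Lemma~\ref{lem:abel} we have $c_1(U'')=L-\Gamma$ with $\Gamma$ effective of degree $O(n)$. So $\tau(U'')\le\rho+O(\sigma)$. Since $h_1\le in+O(d)$, we obtain $\varepsilon(L)\le i\rho+O(\sigma)$.

If $E$ satisfies Lemma~\ref{lem:general} for all standard bundles, then Lemma~\ref{lem:A}(i) gives the upper bound in (i). The lower bound follows from \eqref{eq:h2} and \eqref{eq:chiL}. For (ii), put $L=\Oo(2C+(j-2)N)$, so that $N^j|_C\cong L|_C(2Z)$. The restriction sequence and \eqref{eq:h2} give
\[
h^0(C,E\otimes L)\le h^0(E\otimes L)-\chi(E\otimes L(-C))\le(\rho+O(\sigma))\rk E .
\]
Twisting by $602Z$ adds at most $O(\sigma)\rk E$.

\smallskip
\emph{Jets along a trajectory.} Let $L$ be any line bundle on $X$, trivialized by a rational section. By Lemma~\ref{lem:constants}, a basis of $H^0(\Aa(4C)\otimes L^{-1})$ has non-zero Wronskian with respect to $\delta$. Since $\operatorname{Pic}X$ is countable, all these Wronskians are defined and non-zero at a very general point $o\in\CC^4$. Then
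\begin{equation}\label{eq:zero}
\text{every }\Phi\in H^0(\Aa(4C)\otimes L^{-1})\setminus\{0\}\text{ has order less than }h^0(\Aa(4C)\otimes L^{-1})
\end{equation}
at $o$ along the trajectory of $\delta$. Let $\GG_t\subset\Aa(4C)$ be the subsheaf of sections which vanish at $o$ to order at least $t$ along this trajectory. We show that $\varepsilon(\GG_t)>0$ implies $t=O(\rho)$.

Take $U,U',U''$ as in Lemma~\ref{lem:abel}. The filtration of $\Aa(4C)$ induces one on $U''$. Its non-zero factors are $I_k\otimes L_k$, where $I_k$ is an ideal of finite colength and $L_k=\Oo(4C+j_kN-\Gamma_k)$ with $\Gamma_k$ effective.

The numbers $h(L_k)$ are at most $5n$ and have positive sum. So $|h(L_k)|\le c_0n$ and $\Gamma_k\cdot H=O(n)$. By the first remark, $\tau(L_k)\le\rho+O(\sigma)$. The sum of the $\tau(L_k)$ is $\tau(U'')\rk U''$, which is positive by Lemma~\ref{lem:abel}. Hence $\tau(L_k)$ and $\Gamma_k\cdot C$ are $O(\rho)$, and the same lemma gives $\chi_E(U')=O(\rho)$. Using \eqref{eq:basic} for the $L_k$, we find
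\[
\sum_k\operatorname{colength}I_k=\sum_k\chi_E(L_k)-\chi_E(U)+\chi_E(U')\le O(\rho).
\]

The first factor $I_1\otimes L_1$ is a subsheaf of $\GG_t$. Its inclusion extends to a non-zero section of $\Aa(4C)\otimes L_1^{-1}$, which has order at least $t-\operatorname{colength}I_1$ along the trajectory. By the second remark, applied to the divisors $\Gamma_1+(j-j_1)N$, we have $h^0(\Aa(4C)\otimes L_1^{-1})=O(\rho)$. Now \eqref{eq:zero} gives $t=O(\rho)$.

So $\varepsilon(\GG_t)=0$ for some $t=O(\rho)$. Apply Lemma~\ref{lem:general} to this $\GG_t$ together with all standard line bundles. Then $H^0(E\otimes\GG_t)=0$, which is (iii).
\end{proof}

\section{Main Theorem}

We first bound $n$ in terms of $s$. Then we show that $s$ is small compared with $n$ as soon as $n$ is large.

\subsection{The Wronskian}\label{ss:wronskian}

\begin{proposition}\label{prop:wronskian}
We have $n=O(d\sigma)$.
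\end{proposition}

\begin{proof}
Take $E$ and $t$ from Proposition~\ref{prop:E}. Put $V=H^0(E\otimes\Aa(4C))$ and $r=\dim V=O(\rho\rk E)$. Define $\val$ on $V$ as the minimum over the components, so that $\val\ge-304$. Let $\Phi_1,\dots,\Phi_r$ be a basis adapted to the filtration by $\val$.

For $0\le k\le303$ we count the sections of $E\otimes\Aa_{k+8}(4C)$ with $\val\ge-k$. Lemma~\ref{lem:A}(ii) and Proposition~\ref{prop:E}(i),(ii) give
\[
\frac{\#\{m:\val\Phi_m\ge-k\}}{\rk E}\ \ge\ \rho\Big(4\sum_{i\le k+8}\nu_i-30(\nu_k+3)\Big)-O(\sigma).
\]
Since $\nu_{k+1}+\dots+\nu_{k+8}\ge8\nu_k-36$, it follows that
\[
\frac{\#\{m:\val\Phi_m<-k\}}{\rk E}\ \le\ \rho\Big(4\sum_{i>k}\nu_i-2\nu_k+234\Big)+O(\sigma).
\]
Sum over $k$. As $2\sum\nu_k-234\cdot304=301\cdot302-71136=19766$, we get
\begin{equation}\label{eq:sumval}
\sum_m\val\Phi_m\ \ge\ \Big(-4\rho\sum_ii\nu_i+19766\,\rho-O(\sigma)\Big)\rk E .
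\end{equation}

By Proposition~\ref{prop:E}(iii) we can choose $r$ operators $D_1,\dots,D_r$, each of which applies some $\delta^i$ with $i<t$ to one component, such that
\[
\Theta:=\det(D_l\Phi_m)\in\KK[a,b]
\]
is non-zero. Since $\delta$ does not decrease $\val$, we have $\val\Theta\ge\sum\val\Phi_m$.

The group \eqref{eq:borel} acts linearly on $V$ and commutes with the $D_l$. It therefore multiplies $\Theta$ by its determinant on $V$. This determinant is $t_1^{\gamma}$, where
\[
\gamma=\sum_ii\cdot h^0(E\otimes\Aa^{(i)}(4C))=\Big(4\rho\sum_ii\nu_i+O(\sigma)\Big)\rk E .
\]
Invariance under $b\mapsto b+t_2a$ shows that $\Theta$ does not involve $b$. So $\Theta=\Theta_0\,a^\gamma$ with $\Theta_0\in\KK^*$, and \eqref{eq:sumval} gives
\[
\ord_C\Theta_0=\val\Theta+\gamma\ \ge\ (19766\,\rho-O(\sigma))\rk E .
\]
Now fix $K$ so large that the right-hand side is at least $\rho\rk E$.

It remains to bound the poles of $\Theta_0$ on $\PP^2$. Let $\Gamma$ be the sum of the line at infinity and the divisor of zeros of the polynomial $A$. It has degree at most $d+2$. Away from $C$, the coefficients of a component have poles bounded by $(e+c)\Gamma$. On the affine plane this was seen in the proof of Lemma~\ref{lem:A}. At infinity it holds because the chart $(1/x,y/x)$ replaces $(a,b)$ by $(xa,xb)$. Each application of $\delta$ adds at most $c\,\Gamma$ to the poles.

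Since $\Theta_0$ has as many zeros as poles,
\[
n\,\rho\rk E\ \le\ r\,(e+ct)(d+2)=O(d\rho^2\rk E).
\]
Thus $n=O(d\rho)=O(d\sigma)$.
\end{proof}

\subsection{Long chains of blow-ups}\label{ss:chains}

We need jet modules whose mean weight is close to the top weight, and whose elements of high weight vanish at prescribed symbols.

\begin{lemma}\label{lem:module}
There is an absolute constant $c_1$ with the following property. Let $k\ge100$ be an integer, and let $\Sigma$ be a set of at most $T$ symbols, where $T\ge1$ and $Te^{c_1\sqrt k}\le2^k$. Then there are an integer $j\in[100k,k^2]$ and a jet module $W$ such that:
\begin{enumerate}
\item the elements of $W$ have degree at most $k$ and weight at most $j$;
\item $2\le P\le Te^{c_1\sqrt k}$ and $\bar\jmath\ge j-4k$;
\item the homogeneous elements of $W$ of weight greater than $j-27k$ vanish on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
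Let $q(i)$ be the number of monomials of weight $i$ and degree at most $k$, and put $Q(j)=\sum_{i\le j}q(i)$. By conjugation, $q(i)$ counts the partitions of $i$ into parts at most $k$. So $q$ is non-decreasing, $Q(j)\le2Q(j-1)$, and $Q(k^2)\ge2^k$. We also have the standard bound $Q(j)\le e^{c\sqrt j}$.

The logarithmic derivative of $\prod_{h\le k}(1-x^h)^{-1}$ gives
\[
\Big(j+\frac{k(k+1)}2\Big)q(j)=\sum_{h\le k}h\sum_{i\ge0}q(j-hi)\ \ge\ kQ(j).
\]
Hence $Q(j-1)\le(1-\frac1{2k})Q(j)$ for $j\le k^2$. Let $W^j$ be the jet module of all polynomials of degree at most $k$ and weight at most $j$. For $j\le k^2$ its mean weight is $j-\sum_{i\ge1}Q(j-i)/Q(j)\ge j-2k$.

Let $W\subset W^j$ be spanned by the homogeneous $w$ with the following property: $Dw$ vanishes on $\Sigma$ for every homogeneous $D$ in the enveloping algebra of $\mathfrak n$ such that $Dw$ has weight greater than $j-27k$. This is a jet module satisfying (i) and (iii).

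Only $27k$ weights of $w$ are constrained, and only operators $D$ lowering the weight by less than $27k$ occur. Since $\mathfrak n$ has dimension two in each weight, the Poincar\'e--Birkhoff--Witt theorem and the bound for partitions show that $W$ has codimension at most $Te^{c\sqrt k}$.

Choose the least $j\ge100k$ with $Q(j)\ge2Te^{c\sqrt k}$. If $c_1$ is large enough, then $j\le k^2$ and $Q(j)\le Te^{c_1\sqrt k}$. As $P\ge Q(j)/2$, passing from $W^j$ to $W$ at most doubles the difference between $j$ and the mean weight.
\end{proof}

\begin{proposition}\label{prop:chains}
There is an absolute constant $c_2$ such that, for every integer $D\ge d$,
\[
n\ge e^{c_2\log^2D}\quad\Longrightarrow\quad s=O(n/D^3).
\]
\end{proposition}

\begin{proof}
For large absolute constants $c_3,c_4$ put
\[
k=\lceil c_4\log^2D\rceil,\qquad L=\lceil D^6e^{c_3\sqrt k}\rceil,\qquad t=\lceil4\log D\rceil,\qquad M_i=L^{i+1}\quad(0\le i\le t).
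\]
We specify $c_3$ below, independently of $c_4$. Then we take $c_4$ so large that $k\ge100$ and $M_t\le2^k$. This is possible because $\log M_t=O(\log^2D+c_3\sqrt k\log D)$. Finally we choose $c_2$ so that the hypothesis implies $n\ge2^{5k}\ge M_t^5$.

Fix $i<t$, and write $M=M_{i+1}$. Let $\Sigma$ be the set of symbols of the resonant points $p\in X_M$ with $m_p\le M_i$. It has $O(d^2M_i)$ elements. For large $c_3$, Lemma~\ref{lem:module} applies to $\Sigma$, and Proposition~\ref{prop:ineq} applies to the resulting $W$.

The coefficient of $C^2$ in that proposition lies between $0$ and $j+1$. By Lemma~\ref{lem:resolution} we have $C^2\ge-\sum_p\lambda_p-s_M-O(d^2M)$. Therefore
\[
\sum_p\big((\bar\jmath-\pi_p)m_p-j-1\big)\lambda_p\ \le\ c\big(Pj^2(dn/M+d^2)+P^3d^2+jd^2M\big).
\]
We bound the coefficient of $\lambda_p$ from below in three cases.

\smallskip
\emph{Case} (a): $m_p\le j/(4k)$. The symbols of $p$ have $\gamma_l=0$ for $l\ge m_p$, so $\pi_p\le km_p\le j/4$. Since $m_p\ge2$ and $j\ge100k$, the coefficient is at least $(j/4-4k-1)m_p\ge18km_p$.

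\emph{Case} (b): $j/(4k)<m_p\le M_i$. Here $j+1\le5km_p$ and $\pi_p\le j-27k$. Again the coefficient is at least $18km_p$.

\emph{Case} (c): all other points. Here $j+1\le5km_p$ and $\pi_p\le j$, so the coefficient is at least $-9km_p$.

\smallskip
Dividing by $9k$, we obtain an upper bound for $3\sum_{m_p\le M_i}m_p\lambda_p-\sum_pm_p\lambda_p$. Recall that $P\le cd^2M_ie^{c_1\sqrt k}$, $j\le k^2$ and $M=LM_i$. So for a large absolute constant $c_3$, Lemma~\ref{lem:resolution}(ii) gives
\[
3\,\Omega(M_i)-\Omega(M_{i+1})\ \le\ n/D^3+M^4\ \le\ 2n/D^3 .
\]
Iterating, we get
\[
3^t\big(\Omega(M_0)-n/D^3\big)\le\Omega(M_t)=O(dn).
\]
Since $3^t\ge D^4$, this gives $\Omega(M_0)=O(n/D^3)$. Finally $s\le s_{M_0}+\Omega(M_0)$, and $s_{M_0}=O(n/D^3)$ by Lemma~\ref{lem:resolution}(iii).
\end{proof}

\subsection{Proof of the main results and a conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:s}]
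This is Proposition~\ref{prop:wronskian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D\ge d$, and suppose that $n\ge e^{c_2\log^2D}$. Propositions~\ref{prop:wronskian} and~\ref{prop:chains} give $n\le cn/D^2+cD^3$. This is impossible once $D$ is at least some absolute constant $D_0$. Taking $D=\max(d,D_0)$, we get $n<e^{c_2\log^2D}\le d^{\,c\log d}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Divide $v$ by the common factor of its coefficients, which has degree at most $m$. The resulting foliation has degree $d\le m$, and is not transversely affine by \cite{Sin92}. Foliations of degree at most one are transversely affine, so $d\ge2$. Since there is no rational first integral, the Darboux--Jouanolou theorem \cite{Jou79} allows only $O(d^2)$ irreducible invariant curves. Theorem~\ref{thm:main} bounds the degree of each of them.

The Zariski closure of an algebraic limit cycle is invariant, and $v$ has no zero on the cycle. So the cycle is a connected component of the real locus of the union of all invariant curves. A real plane curve of degree $n$ has $O(n^2)$ connected components.
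\end{proof}

The factor $\log d$ in the exponent comes only from Proposition~\ref{prop:chains}. We have not been able to remove it, but we expect that this is possible.

\begin{conjecture}
In Theorem~\ref{thm:main} one has $\deg C\le d^{\,c}$ for an absolute constant $c$.
\end{conjecture}

\end{document}
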